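# Finding the k-Vertex Strongly Connected Components for All k at Once

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximal $k$-vertex strongly connected subgraphs of a directed graph, taken over all $k$, form a hierarchy. We compute a $(1+\varepsilon)$-approximation of this hierarchy in time $m^{1+o(1)}/\varepsilon$, however large the connectivities are. We compute it exactly in time $\kappa\, m^{1+o(1)}\le m^{3/2+o(1)}$, where $\kappa$ is the number of its levels. On sparse graphs, the best published bound for the single level $k=2$ is $O(m^{3/2})$. A reduction from triangle detection shows that the factors $1/\varepsilon$ and $\kappa$ cannot be improved polynomially without detecting triangles in truly subcubic time. The main tool is a deterministic data structure that monitors the local cuts around many vertices under vertex deletions.

## 1 Introduction

**Problem Description.** Let $G$ be a simple directed graph with $n$ vertices and $m\ge n$ edges. A vertex set $C$ is *$k$-connected* if $|C|>k$ and $G[C]$ stays strongly connected when any set of fewer than $k$ vertices is removed. The maximal $k$-connected sets are the *$k$-vertex strongly connected components* (kvSCCs). Unlike [HKL15], we do not count degenerate components with at most $k$ vertices.

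Every component of level $k+1$ lies in a component of level $k$. For undirected graphs, which we view as bidirected, this hierarchy is known in network analysis as structural cohesion [MW03]. Let $\kappa$ be the largest $k$ for which a $k$-connected set exists, or $1$ if there is none.

**Our Results.** Both algorithms below are randomized. They are correct with high probability, and the time bounds hold in expectation.

**Theorem 1.1.** *For $0<\varepsilon\le1$ one can compute in time $m^{1+o(1)}/\varepsilon$, for all $k\geq 1$ simultaneously, a family $\mathcal F_k$ of $k$-connected sets such that every $\lfloor(1+\varepsilon)k\rfloor$-connected set is contained in a member of $\mathcal F_k$. Only $O(\varepsilon^{-1}\log n)$ of the families are distinct.*

**Theorem 1.2.** *The kvSCCs for all $k\ge1$ can be computed in total time $\kappa\,m^{1+o(1)}\le m^{3/2+o(1)}$. Those for all $k\le k_0$ can be computed in time $k_0\,m^{1+o(1)}$.*

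In particular, the highest connectivity of a subgraph containing $v$ can be approximated for all vertices $v$ in almost-linear time.

The loss for exact answers has a concrete cause. An exact algorithm with time $m^{1+o(1)}$ for every $k$ would detect triangles in time $n^{2+o(1)}$. One with time $m^{1+o(1)}k^{1-\delta}$ would detect them in truly subcubic time (Appendix B).

We do not reach the linear time asked for in the case $k=2$, and we do not rule out an improvement of the factor $\kappa$ by fast matrix multiplication.

**Related Work.** The classical method splits the graph along a small separator and recurses [Mat78, Mak88]. Henzinger, Krinninger and Loitzenbauer [HKL15] implemented it in time $O(n^2)$ for $k=2$ and $O(n^3)$ for constant $k$. Chechik et al. [CHI+17] obtained $O(m^{3/2})$ for $k=2$ by local search. Forster et al. [FNS+20] improved the dependence on $k$ of this approach for edge connectivity. We know of no published bound below $m^{3/2}$ for general sparse directed graphs, even for $k=2$.

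Finding a *single* cut is better understood. A minimum vertex cut of a directed graph can be approximated in almost-linear time [Qua26, Mos26] and computed exactly in time $n^{2+o(1)}$ [CMT26]. A minimum edge cut can be computed in almost-linear time [FLSW26]. These results do not bound the cost of the recursion, in which $\Theta(n)$ cuts may appear one after the other.

**Techniques.** We sample terminals and monitor, for each of them, whether it lies in a small set with few in-neighbors. As in local flow algorithms [OZ14, NSY19], every vertex receives a small supply, which limits how far a relevant cut can extend. As in the static algorithms of Quanrud [Qua26] and Mosenzon [Mos26], we repeatedly halve the set of terminals and restrict each half to a smaller region.

Under deletions these regions can move, and the difficulty is to bound everything that *ever* enters one. We maintain dual potentials with the min-ratio cut method of van den Brand et al. [BCK+24]. When the potential of a vertex becomes high, the vertex enters the region for good and loses half of its supply. This lowers the dual objective in proportion to its degree, which gives the bound. A higher connectivity threshold only raises the demands of the terminals, so one structure serves all thresholds between $K$ and $2K$.

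The cuts that we remove depend on the sample. We control this dependence with a sequence of independent samples, each consulted only when the earlier ones find nothing.

**Outline.** Section 2 fixes notation and states the cited tools. Section 3 presents the data structure. Section 4 treats the thresholds between $K$ and $2K$, and Section 5 derives the two theorems. The remaining proofs are in Appendix A, and the reduction is in Appendix B.

## 2 Preliminaries

For a vertex set $L$, let $N^-(L)$ be the set of vertices outside $L$ that have an edge into $L$. We write $x_+=\max(x,0)$ and $w(L)=\sum_{v\in L}w(v)$. The terms "polynomial", "$m^{o(1)}$" and "with high probability" always refer to the size $m$ of the original input, which we assume to be sufficiently large.

**Separations.** A *separation* of a graph is a partition $(L,Z,R)$ of its vertices with $L,R\ne\emptyset$ and no edge from $R$ to $L$. Its *order* is $|Z|$. A set of more than $k$ vertices is $k$-connected if and only if it induces a graph with no separation of order less than $k$. If $|Z|<k$, then every $k$-connected set lies in $L\cup Z$ or in $R\cup Z$.

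**Static Cuts.** A maximum flow with polynomially bounded integer capacities can be computed deterministically in almost-linear time [BCK+23]. A separation of minimum order in a non-complete directed graph on $p$ vertices can be found with probability at least $1/2$ in expected time $p^{2+o(1)}$ [CMT26].

**Min-Ratio Cuts.** Consider a graph with positive edge weights $u$ of polynomially bounded ratio, a vector $g$ on the nodes with sum zero, and node potentials $y$. Let $u(\partial C)$ be the weight of the edges with exactly one end in $C$.

**Theorem 2.1** ([BCK+24, Section 3]). *For some $\alpha=m^{o(1)}$ there is a deterministic data structure with the following properties.*

1. *It supports node insertions, edge insertions and deletions, transfers of $g$-value between two nodes, and queries of $y$, each in amortized time $m^{o(1)}$.*
2. *After each update it holds an implicit set $C$. It returns $g(C)\le0$ and a number $b\ge u(\partial C)$ with $g(C)/b\le\alpha^{-1}\min_{C'}g(C')/u(\partial C')$.*
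3. *For $0<\eta\le1/b$ it can raise $y$ by $\eta$ on $C$, up to a common shift, in the same amortized time. Given a fixed parameter $\rho$, it then reports a set of edges. This set includes every edge $e$ whose potential difference has changed by at least $\rho/u(e)$ since $e$ was inserted or last reported. After $s$ such operations at most $s\,m^{o(1)}/\rho$ edges have been reported.*

We restart an instance whenever its size doubles, so small instances pay only for their own size. As in [BCK+24], numbers are kept to polylogarithmically many bits.

## 3 Isolated sets under vertex deletions

In this section $H$ is a directed graph that undergoes vertex deletions. Every vertex has a fixed integer weight $w(v)\ge\max(1,\mathrm{Indeg}(v))$. We are given a *rate* $\sigma>0$ and a *threshold* $d>0$. The threshold is raised at most $q$ times and never exceeds $d_{\max}$. All these numbers are polynomially bounded multiples of $1/Q$, for a polynomially bounded integer $Q$.

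**Definition 3.1.** *Let $\beta(L)=|N^-(L)|+\sigma w(L)$, evaluated in the current graph. A vertex $t$ is* isolated *if $\beta(L)<d$ for some $L\ni t$. We denote by $L_t$ the inclusion-minimal minimizer of $\beta$ among the sets that contain $t$.*

The set $L_t$ is unique because $\beta$ is submodular. An isolated vertex stays isolated until it is deleted.

**Theorem 3.2.** *Let $T$ be a set of terminals. There is a deterministic data structure that reports every terminal as soon as it is isolated. It can also return, once for each isolated terminal $t$ and at any requested time, the current set $L_t$. Its total time is*
$$\bigl(w(V(H))+|T|\,(d_{\max}/\sigma+q)\bigr)\,m^{o(1)}.$$

The structure has two kinds of parts. Each part sees only a *region* $U$, which starts empty and into which vertices are inserted. In the bounds below, $w(U)$ counts all vertices ever inserted. In-neighbors are always taken in all of $H$.

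**Lemma 3.3 (Tester).** *For a single vertex $t$, one can detect the first time at which some $L\subseteq U$ satisfies $t\in L$ and $\beta(L)<d$. The total time is $(w(U)+q)\,m^{o(1)}$.*

**Lemma 3.4 (Filter).** *For a set $T$ of terminals, one can maintain a growing set $S\subseteq U$ of* selected *vertices such that after every update:*

1. *$w(S)\le 16\,|T|\,d_{\max}/\sigma+w(U)/4$, counting all vertices ever selected;*
2. *if $t\in T$ is isolated and $L_t\subseteq U$, then $L_t\subseteq S$.*

*The total time is $(w(U)+|T|(d_{\max}/\sigma+q))\,m^{o(1)}$.*

Both parts are deterministic. Theorem 3.2 follows by arranging filters in a binary tree with testers at the leaves.

## 4 kvSCCs for all k between K and 2K

Let $K$ and $\Delta$ be powers of two with $\Delta=1$ or $\Delta\le K/3$. A *round* treats the thresholds $k=K+\Delta,K+2\Delta,\dots,2K$. For a threshold $k$ let
$$k'=k+\Delta-1,\qquad k''=k+2\Delta-2.$$
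Then $k\le k'\le k''<3K$, and the three numbers coincide if $\Delta=1$.

A *piece* is a vertex set $W$ together with a threshold $k$. It is *clean* if all in- and out-degrees in $G[W]$ are at least $k''$. A round starts with the piece $V$ at threshold $K+\Delta$ and uses three operations.

- **Clean.** Delete vertices of too small degree until the piece is clean. Discard it if it becomes empty. This is done at the start and after each of the other two operations.
- **Split.** Given a separation $(L,Z,R)$ of order less than $k'$ in $G[W]$ or its reverse, replace $W$ by $L\cup Z$ and $R\cup Z$.
- **Advance.** Add $W$ to $\mathcal F_k$. Then raise the threshold by $\Delta$, or discard the piece if $k=2K$.

**Lemma 4.1.** *A round has at most $2m/(K\Delta)$ splits and advances, and each family $\mathcal F_k$ has total size $O(m)$.*

A piece is *small* if it induces fewer than $200K^2$ edges. A clean small piece has $O(K)$ vertices. We process it by $O(\log m)$ runs of the algorithm of [CMT26]. We split it if a separation of order less than $k$ is found, and advance it otherwise.

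Any other clean piece $W_0$ starts a *phase*. Let $M$ be its number of edges, and let $w(v)$ be the total degree of $v$ in $G[W_0]$. Let $I\ge1$ be the largest integer with $2^I\le \Delta M/(60K)$. The phase follows one current piece $W\subseteq W_0$ and searches it with an ordered list of *detectors*. Each detector has an ordered set of *tokens* and a number $\tau$.

**Vertex detectors.** For $i=0,\dots,I$ in this order, there is one detector for $G[W]$ and one for its reverse. It uses
$$\sigma_i=\frac{\Delta}{2^{i+1}},\qquad d_i=k-1+\Delta\Bigl(1-\frac{i}{2I}\Bigr),\qquad \tau=\frac{2^i}{I}.$$
Each vertex $t$ has $w(t)$ tokens. They are *active* if $t\in W$ is isolated for rate $\sigma_i$ and threshold $d_i$. To *use* such a token, split with $L=L_t$ and $Z=N^-(L_t)$, and keep $W\setminus L$ as the current piece.

**The pair detector.** The last detector has $\tau=2^IM/6$ and $w(r)w(t)$ tokens for each ordered pair $(r,t)$. They are active if $G[W]$ has a separation of order less than $k$ with $r\in R$ and $t\in L$. To use such a token, find such a separation by a fixed deterministic flow algorithm. Split along it and keep the piece with more edges.

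A token *dies* when one of its vertices leaves the current piece. A token that is used always dies.

**Lemma 4.2.** *Suppose that $G[W]$ has at least $M/2$ edges. Using an active token performs a valid split, and the piece that is not kept has at most $2M/3$ edges. If no earlier detector has an active token, then at least $\tau$ active tokens of the same detector die.*

For each detector we draw $J=\lceil\log_2m\rceil+2$ independent samples. A sample contains each token independently with probability $\min(1,c\ln m/\tau)$, where $c$ is a large constant.

> **Procedure** Phase$(W_0,k)$
>
> 1. Draw the samples and set $W\leftarrow W_0$.
> 2. While $W$ has not been discarded and $G[W]$ has at least $M/2$ edges:
>    - Scan the detectors in order, and within each detector its samples in order.
>    - If some sample contains an active token, use the first active token of the first such sample, and set the other piece aside. Otherwise advance $W$.
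>    - Clean $W$.
> 3. Process recursively $W$, if it remains, and the pieces set aside.

**Lemma 4.3.** *With high probability the following holds throughout a phase: if any token is active, the scan stops in the first detector that has an active token.*

**Theorem 4.4 (Correctness).** *With high probability, for every threshold $k$ of the round, all members of $\mathcal F_k$ are $k$-connected, and every $k''$-connected set is contained in a member. If $\Delta=1$, then $\mathcal F_k$ is the set of kvSCCs.*

**Theorem 4.5 (Runtime).** *A round can be implemented in expected time $(K/\Delta)\,m^{1+o(1)}$.*

## 5 Extension to all k

Let $\mathcal F_1$ consist of the strongly connected components with at least two vertices. We run one round on $G$ for each of $K=1,2,4,\dots$, as long as $\mathcal F_K$ is nonempty. Hence only rounds with $K\le\kappa$ are run.

For Theorem 1.2 take $\Delta=1$. The running times form a geometric series, which we may also stop at $k_0$. A $\kappa$-connected set induces more than $\kappa^2$ edges, so $\kappa\le\sqrt m$.

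For Theorem 1.1 let $\Delta$ be the largest power of two that is at most $\max(1,\varepsilon K/3)$. Then $K/\Delta\le6/\varepsilon$, which gives the running time and the number of distinct families. For $K<j\le2K$ let $\mathcal F_j$ be the family of the smallest threshold $k\ge j$. Its members are $j$-connected, and
$$k''\le j+3(\Delta-1)\le\lfloor(1+\varepsilon)j\rfloor .$$
If $\mathcal F_K$ is empty, then no $\lfloor(1+\varepsilon)K\rfloor$-connected set exists, and all later families can be taken empty. This proves both theorems.

# Appendix

## A Missing proofs

### A.1 Tight potentials

A *network* has a source $s$, a sink $z$, and arcs $a$ with capacities $c_a>0$. A *potential of height $h$* is a function $y$ on the nodes with $y(s)=0$ and $y(z)=h$. For $a=(x,x')$ let $\delta_a=y(x')-y(x)$.

We call $y$ *tight* if there is a feasible flow $f$, conserved at all nodes other than $s$ and $z$, such that
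$$(c_a-f_a)\,\delta_a\le1\ \text{ if }\delta_a>0,\qquad f_a\,|\delta_a|\le1\ \text{ if }\delta_a<0.\tag{1}$$
The flow is used only in the analysis. For a parameter $\Lambda=\Theta(\log m)$ define
$$\psi_a(\delta)=c_a\delta_++\Lambda-\tfrac12\ln(1+c_a|\delta|),\qquad \Phi=\sum_a\psi_a(\delta_a).$$

Our networks start without arcs. They change by insertions and deletions and by capacity increases, and new nodes get potential $0$. Let $\Gamma$ be the total amount by which insertions and capacity increases have raised $\Phi$.

**Lemma A.1.** *Suppose that the number of arcs, $h$, $\Gamma$, the capacities and their inverses are polynomially bounded. Suppose also that every node other than $s$ and $z$ is reachable from $s$ and has an arc to $s$. For a suitable $\Lambda$, tightness can be restored after every update by a sequence of* steps *with the following properties.*

1. *Always $\psi_a(\delta_a)\ge c_a(\delta_a)_+$, and hence $0\le\Phi\le\Gamma$.*
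2. *Every step lowers $\Phi$ by at least $\gamma$, for a fixed $\gamma=m^{-o(1)}$.*
3. *The amortized time is $m^{o(1)}$ per step and per changed arc.*
4. *Every arc has an explicit record $\tilde\delta_a$, which is occasionally reset to $\delta_a$. Between steps, $|\delta_a-\tilde\delta_a|\le(1/c_a+|\tilde\delta_a|)/16$.*

*Proof.* Let $Y$ be the largest absolute potential of a node other than $z$. The paths from and to $s$ give $\sum_ac_a(\delta_a)_+\ge c_{\min}Y$. The negative terms of $\Phi$ grow only logarithmically in $Y$. Thus a polynomial bound on $\Phi$ gives a polynomial bound on $Y$. Choose $\Lambda$ above the resulting bound on $\frac12\ln(1+c_a|\delta_a|)$. Then deletions do not raise $\Phi$, and Property 1 follows by induction from Property 2.

Put $u_a(\delta)=1/(1/c_a+|\delta|)$. We have $\psi_a'=u_a/2$ for $\delta\le0$, $\psi_a'=c_a-u_a/2$ for $\delta\ge0$, and $\psi_a''=u_a^2/2$. Let
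$$\tilde u_a=u_a(\tilde\delta_a),\qquad \tilde f_a=\psi_a'(\tilde\delta_a),\qquad \rho=1/(16\alpha).$$
If $\tilde u_a|\delta-\tilde\delta_a|\le r\le1/8$, then $\psi_a''\le\tilde u_a^2$ between $\delta$ and $\tilde\delta_a$, and so
$$|\psi_a'(\delta)-\tilde f_a|\le r\,\tilde u_a.\tag{2}$$

Apply Theorem 2.1 to the network with $s$ and $z$ identified, adding $h$ to the difference of every arc into $z$. The weights are $\tilde u$, and $g$ is the net inflow of $\tilde f$. Whenever an arc is inserted, changed or reported, we reset its record and update $\tilde u$ and $g$. This gives Property 4.

While $g(C)/b\le-4\rho$, perform a step: raise $y$ on $C$ by $\rho/b$. During the step every arc satisfies (2) with $r=2\rho$. Therefore $\Phi$ changes by at most
$$(\rho/b)\,(g(C)+2\rho b)\le-2\rho^2.$$
This gives Property 2, and Theorem 2.1 gives Property 3.

When no step applies, $|g(C')|\le\tilde u(\partial C')/4$ for all sets $C'$. By the max-flow min-cut theorem, $\tilde f$ can be turned into a conserved flow $f$ by changing each $\tilde f_a$ by at most $\tilde u_a/4$. This flow is feasible because $\tilde u_a/2\le\tilde f_a\le c_a-\tilde u_a/2$.

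By (2) and $\tilde u_a\le\frac{17}{16}u_a(\delta_a)$, we have $|f_a-\psi_a'(\delta_a)|\le u_a(\delta_a)/2$. So $c_a-f_a\le u_a(\delta_a)$ if $\delta_a>0$, and $f_a\le u_a(\delta_a)$ if $\delta_a<0$. Since $u_a(\delta)|\delta|\le1$, we obtain (1). ∎

### A.2 Testers and filters

The network of a region $U$ has a node $v^-$ for each $v\in U$ and a node $v^+$ for each $v\in U\cup N^-(U)$. Its arcs are as follows.

- Each $v^+$ has one incoming *unit arc* of capacity $1$. It comes from $v^-$ if $v\in U$, and from $s$ otherwise.
- Each edge $(x,v)$ with $v\in U$ gives an *edge arc* $(x^+,v^-)$. Its capacity $C_\infty$ is a polynomial that exceeds $d_{\max}$ and $1+m\sigma$.
- Each $v^-$ has *supply arcs* from $s$, specified below.
- Each terminal $t\in U$ has a *sink arc* $(t^-,z)$. All sink arcs have the same capacity $\hat d\le d$, specified below.
- Each node $v^\pm$ has a *floor arc* to $s$ of capacity $C_0$.

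For $L\subseteq U$ let $X(L)$ consist of the nodes $v^-$ with $v\in L$ and the tails of all edge arcs into these nodes. The arcs entering $X(L)$ are the supply arcs of $L$ and exactly $|N^-(L)|$ unit arcs. Conversely, suppose that no edge arc enters a node set $X\not\ni s$. Then at least $|N^-(L)|$ unit arcs enter $X$, where $L=\{v:v^-\in X\}$.

Deleting a vertex of $H$ deletes its nodes. Nodes $x^+$ that have lost all their edge arcs may stay. Inserting $v$ into $U$ creates $O(w(v))$ arcs. It also moves the tail of an existing unit arc of $v$ from $s$ to $v^-$, which leaves $\Phi$ unchanged.

We choose $C_0$ to be $C_\infty$ times a polynomial upper bound on $\Gamma$. By Lemma A.1(1), all potentials are then at least $-1/C_\infty$. So a new arc other than a sink arc raises $\Phi$ by at most $\Lambda+1$. A sink arc, including its later capacity increases, raises $\Phi$ by at most $\hat dh+\Lambda+1$. Inductively,
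$$\Gamma\le|T|\,\hat d\,h+B,\qquad\text{where } B=c_1\Lambda\,w(U)\tag{3}$$
for an absolute constant $c_1$. These choices are not circular: all polynomial bounds can be fixed using $\Lambda\le m$, and $\Lambda$ is chosen last.

*Proof of Lemma 3.3.* We start when $t$ enters $U$ and stop if $t$ is deleted. Each $v^-$ gets one supply arc of capacity $\sigma w(v)$. Let $\hat d=d-1/(2Q)$, and let $h$ be a polynomial that always exceeds $2Q(B+1)$. We raise an alarm if the number of steps exceeds $B/\gamma$, or if $y$ is tight and $y(t^-)\ge h-2Q$. The time bound follows from Lemma A.1.

Suppose that no set $L$ as in the lemma exists. For $0\le\theta<h$, the capacity entering $\{y>\theta\}$ is at least $d$ if this set contains $t^-$, and at least $\hat d$ otherwise. Integrating over $\theta$ gives
$$\Phi\ge\hat dh+\frac{\min(y(t^-)_+,h)}{2Q}.$$
By (3), the steps have lowered $\Phi$ by at most $B$ in total, and $y(t^-)\le2QB<h-2Q$. So there is no alarm.

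Suppose that such a set $L$ exists. Every feasible flow sends at most $\beta(L)\le d-1/Q$ into $X(L)$, and hence at most that much through the sink arc. By (1), a tight potential has $h-y(t^-)\le2Q$. So one of the two alarms is raised. ∎

*Proof of Lemma 3.4.* Each $v^-$ gets two supply arcs of capacity $\sigma w(v)/4$. Let $\hat d=d$ and $h=c_2\Lambda/\sigma$ for a large constant $c_2$.

Whenever the record of a supply arc of an unselected vertex $v$ is reset to a value of at least $h/4$, we select $v$ and delete one of its two supply arcs. By Lemma A.1(4), every unselected vertex has $y(v^-)\le h/2$. There are at most $\Gamma/\gamma$ steps, so the time bound follows from (3).

Selecting $v$ lowers $\Phi$ by at least $\sigma w(v)h/16$. Hence $\sigma w(S)h/16\le|T|d_{\max}h+B$. For $c_2\ge64c_1$ this is Property 1.

For Property 2, let $y$ be tight with flow $f$, and put $L=L_t$ and $X=X(L)$. For $h/2\le\theta<h$ define
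$$X'=\{x\in X:y(x)\le\theta\},\quad X''=X\setminus X',\quad L'=\{v\in L:v^-\in X'\},\quad L''=L\setminus L'.$$
Let $\mu(\theta)=w(L')$. It suffices to show that $\mu(h/2)=0$.

Call $\theta$ *regular* if no edge arc goes from $X'$ to $X''$. An edge arc carries flow at most $1$, so by (1) its difference is at most $1/(C_\infty-1)$. The irregular values therefore have measure at most $1/\sigma$.

For regular $\theta$, let $e(\theta)$ be the sum of three quantities:

- the unused capacity of the unit arcs from $X'$ to $X''$;
- the unused capacity of the sink arc of $t$, if $t\in L'$;
- the flow on the arcs from $X''$ to $X'$.

Let $a'$ and $a''$ count the unit arcs from outside $X$ into $X'$ and $X''$, so that $a'+a''=|N^-(L)|$. Let $a$ count the unit arcs from $X'$ to $X''$. No edge arc enters $X''$, so $|N^-(L'')|\le a''+a$. Conservation of flow on $X'$ gives
$$a+d\,[t\in L']\le a'+\sigma\mu(\theta)/2+e(\theta),$$
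where $[\cdot]$ is the indicator. Consequently
$$|N^-(L'')|+d\,[t\in L']\le|N^-(L)|+\sigma\mu(\theta)/2+e(\theta).\tag{4}$$

The left side of (4) is at least $|N^-(L)|+\sigma\mu(\theta)$. If $t\in L''$, this follows from $\beta(L'')\ge\beta(L)$. If $t\in L'$, it follows from $d>\beta(L)$. Thus
$$e(\theta)\ge\sigma\mu(\theta)/2\quad\text{for all regular }\theta.\tag{5}$$

By (1), each arc contributes at most $1$ to the integral of $e$. An arc that contributes at a regular $\theta$ is of one of four types:

- the sink arc of $t\in L'$;
- an edge arc into $v^-$ with $v\in L'$;
- the unit arc of a vertex of $L'$;
- a unit arc whose head $x^+$ lies in $X'$.

In the last case $x$ has an edge into $L$, and by regularity this edge ends in $L'$. As $L'$ grows with $\theta$, at most $4\mu(\theta_1)$ arcs contribute at regular values up to any given $\theta_1$.

Now integrate (5) over the regular values in $[\theta,\theta+17/\sigma]$. This gives $8\mu(\theta)\le4\mu(\theta+17/\sigma)$, as long as $\theta+17/\sigma<h$. So $\mu$ doubles $\Omega(c_2\Lambda)$ times between $h/2$ and $h$. Since $\mu$ is an integer and polynomially bounded, $\mu(h/2)=0$ for large $c_2$. ∎

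*Proof of Theorem 3.2.* Take a balanced binary tree with leaf set $T$. Each inner node runs a filter for the terminals below it, and each leaf runs a tester. The region of the root is $V(H)$. The region of any other node is the selected set of its parent. Updates are processed from the root downwards. Each vertex keeps a list of the networks in which it occurs, so a deletion is passed only to these.

Let $s_j$ be the total weight of the regions at depth $j$. Lemma 3.4(1) gives $s_{j+1}\le32|T|d_{\max}/\sigma+s_j/2$. Hence $s_j\le w(V(H))+64|T|d_{\max}/\sigma$ at each of the $O(\log m)$ depths. This gives the time bound.

If $t$ is isolated, Lemma 3.4(2) shows by induction that $L_t$ lies in the region of its leaf. So the tester of $t$ raises its alarm exactly when $t$ becomes isolated. The filters keep running after an alarm, so the containment continues to hold. On request, $L_t$ is read off the minimum cut closest to $t^-$ in the network of the leaf region, by one static maximum flow computation. ∎

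### A.3 The algorithm for a round

*Proof of Lemma 4.1.* Define the *excess* of a piece as $x(W)=(|W|-k'+1)_+$. After the first cleaning it is at most $m/K$. A nonempty clean piece has excess at least $\Delta+1$.

The same holds for both pieces created by splitting a clean piece. Indeed, $L\cup Z$ contains a vertex with all its in-neighbors, and $R\cup Z$ contains one with all its out-neighbors. Since $|Z|\le k'-1$, the two excesses sum to at most $x(W)$. An advance lowers the excess by at least $\Delta$, and cleaning does not raise it.

Therefore every split and every advance lowers $\sum_W(x(W)-\Delta/2)_+$ by at least $\Delta/2$. This proves the first claim. The members of $\mathcal F_k$ have total excess at most $m/K$, and each satisfies $|W|\le(1+3K)\,x(W)$. This proves the second. ∎

#### A.3.1 Correctness

*Proof of Lemma 4.2.* Consider a vertex detector of index $i$, and let $L=L_t$. From $\beta(L)<d_i\le k'$ we get $|Z|<k'$ and $w(L)<3K/\sigma_I\le M/10$. So $L\cup Z$ induces at most $M/10+9K^2<M/2$ edges. In particular $R=W\setminus(L\cup Z)$ is nonempty, and the split is valid.

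All $w(L)$ tokens of $L$ are active and die. For $i=0$ we have $w(L)\ge1\ge\tau$. If $i>0$ and no earlier token is active, then $|Z|+2\sigma_iw(L)\ge d_{i-1}$. Subtracting $|Z|+\sigma_iw(L)<d_i$ gives $\sigma_iw(L)>\Delta/(2I)$, that is, $w(L)>\tau$.

Now consider the pair detector. The piece with fewer edges has at most $(M+9K^2)/2\le2M/3$ edges. All $w(R)w(L)$ tokens of pairs in $R\times L$ are active and die.

Suppose that no earlier token is active. Then $w(L)\ge2^I$, since otherwise $|N^-(L)|+\sigma_Iw(L)<k-1+\Delta/2=d_I$. The reverse graph gives $w(R)\ge2^I$. Moreover $w(L)+w(R)\ge M/2-9K^2\ge M/3$. Hence $w(R)w(L)\ge2^IM/6=\tau$. ∎

*Proof of Lemma 4.3.* Which tokens are active, and what using one does, depends only on the current piece and threshold. We may therefore reveal the samples lazily. When the scan reaches a sample, it goes through the active tokens in order. It tosses the coin of each token not yet inspected in this sample, and it stops at the first head. A token that shows heads dies, so every live inspected token has shown tails.

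For each sample, the coins in order of inspection are independent. With high probability no sample has $\lceil\tau/4\rceil$ consecutive tails. Assume this. Then a sample in which the scan has stopped $s$ times has shown fewer than $(s+1)\tau/4$ tails.

Suppose that the claim fails, and consider the first failure. The scan then passes all $J$ samples of a detector that has an active token, while no earlier detector has one. Let $s_j$ be the number of previous stops in sample $j$ of this detector. Count the failure as the only stop in a fictitious sample $J+1$, using an arbitrary active token, so that $s_{J+1}=1$.

At each of these stops no earlier detector had an active token. By Lemma 4.2, each stop in sample $j+1$ kills at least $\tau$ active tokens. All of them have shown tails in sample $j$, and different stops kill different tokens. Hence
$$s_{j+1}\,\tau<(s_j+1)\,\tau/4,$$
so $s_j\ge4s_{j+1}$. It follows that $s_1\ge4^J>4m^2$. This exceeds the number of tokens, a contradiction. ∎

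*Proof of Theorem 4.4.* If the current piece of a phase has a separation of order less than $k$, then a pair token is active. By Lemma 4.3 the piece is not advanced. The same holds for small pieces with high probability. A nonempty clean piece has more than $k$ vertices, so every member of $\mathcal F_k$ is $k$-connected.

Let $C$ be $k''$-connected. At thresholds up to $k$, cleaning never removes a vertex of $C$ from a piece that contains $C$. A split leaves $C$ inside one of the two new pieces. Thus some piece containing $C$ is advanced at threshold $k$.

Finally let $\Delta=1$. Two members of $\mathcal F_k$ descend from different sides of a split of order less than $k$, so they share fewer than $k$ vertices. Hence no member contains another. The members are $k$-connected and cover all $k$-connected sets, so they are exactly the maximal ones. ∎

#### A.3.2 Runtime

*Proof of Theorem 4.5.* Each operation on a small piece takes time $K^2m^{o(1)}$. Finding the edges inside the separator of any split takes $O(K^2)$ adjacency lookups. By Lemma 4.1, these costs and the cost of the output sum to $(K/\Delta)\,m^{1+o(1)}$.

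Consider a phase with $M$ edges. The samples can be drawn in time nearly proportional to their sizes, by skipping geometrically distributed gaps. The threshold is raised at most $K/\Delta$ times.

For each sample of a vertex detector of index $i$, apply Theorem 3.2 to the vertices with a sampled token. Their expected number is $O(M\log^2m/2^i)$, and $d_{\max}/\sigma_i=O(2^iK/\Delta)$. So the expected time is $(K/\Delta)\,M\,m^{o(1)}$. Apart from the lookups counted above, splitting off $L_t$ takes time $O(w(L_t))$.

A sample of the pair detector has expected size $O(M\log m/2^I)=O((K/\Delta)\log m)$. For each sampled pair $(r,t)$ we run a tester for $t$, until $r$ or $t$ is deleted. Its region is $W_0$ without $r$ and the out-neighbors of $r$, its rate is $1/(2M+1)$, and its threshold is $k$. The term $\sigma w(L)$ is less than $1$, so the tester raises its alarm exactly when the pair becomes active. The tester, and the at most one split caused by the pair, take time $M\,m^{o(1)}$.

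Each sample keeps its active tokens in a priority queue, so a scan takes polylogarithmic time. Altogether a phase takes expected time $(K/\Delta)\,M\,m^{o(1)}$.

By Lemma 4.2, every piece that a phase passes on has at most $2M/3$ edges. The recursion of phases therefore has depth $O(\log m)$.

For a piece with $m_W$ edges let $p(W)=(m_W-9K^2)_+$. A split duplicates fewer than $9K^2$ edges, and neither new piece has more edges than $W$. So the values $p$ of the two new pieces sum to at most $p(W)$. A piece that starts a phase has $m_W\le2p(W)$. Hence the phases at one depth have at most $2m$ edges in total, and summing over the depths proves the theorem. ∎

## B Remark on relation to triangle detection

The following construction adapts the connection between triangles and simplicial vertices found by Kratsch and Spinrad [KS06].

**Lemma B.1.** *Let $F$ be a tripartite graph with parts $A,B,C$, where $|A|=N$ and $|B|=|C|=b\le N$. In time $O(Nb)$ one can build an undirected graph $G$ with $\Theta(Nb)$ edges such that, for $k=2b+1$, a vertex $a\in A$ lies in a kvSCC of $G$ if and only if it lies in no triangle of $F$.*

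*Proof.* Let $P$ be a set of $2b$ new vertices. Take the complete graph on $B\cup C\cup P$ and remove the edges of $F$ between $B$ and $C$. For each $a\in A$, pad the neighborhood of $a$ in $F$ with vertices of $P$ to a set $Z_a$ of size $k-1$. Add $a$ and a new vertex $a'$, and join them to each other and to all of $Z_a$. The set $Z_a$ is a clique if and only if $a$ lies in no triangle of $F$.

If $Z_a$ is a clique, then $Z_a\cup\{a,a'\}$ is a clique on $k+1$ vertices and hence $k$-connected.

Conversely, $a$ has degree $k$, so a $k$-connected set containing $a$ contains $Z_a\cup\{a,a'\}$. It has no further vertex, since $Z_a$ would separate that vertex from $a$. A $k$-connected set with $k+1$ vertices is a clique. ∎

Triangle detection in an $N$-vertex graph reduces to $O((N/b)^2)$ such instances. Fix $0<\lambda\le1$ and let $b=\lceil N^\lambda\rceil$. An exact algorithm with time $m^{1+o(1)}k^{1-\delta}$ would then detect triangles in time $N^{3-\lambda\delta+o(1)}$. For $\lambda=\delta=1$ this is $N^{2+o(1)}$.

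The same conclusions follow from an algorithm for the problem of Theorem 1.1 with time $m^{1+o(1)}/\varepsilon^{1-\delta}$. For $\varepsilon=1/(k+1)$, the members of $\mathcal F_k$ cover exactly the vertices that lie in kvSCCs.
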